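\documentclass{amsart}
\usepackage{amscd}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\sm}{\setminus}

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{Link homotopy, configuration spaces and 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify links up to link homotopy in an arbitrary 3-manifold $M$. There may be any number of components, and each component may be a connected graph. If $M$ is not compact, we show that a complete invariant is the homotopy class of Koschorke's map from the product of the components to the configuration space of $M$. We also determine which homotopy classes occur. If $M$ is closed the invariant can fail, but it is complete again after deleting a point from $M$. The main tools are homotopy fibers of forgetful maps with sections and the higher Blakers--Massey theorem.
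\end{abstract}

\section{Introduction}

Let $M$ be a connected 3-manifold without boundary, and let $A_1,\dots,A_n$ be finite connected graphs. A link map in $M$ is a family of continuous maps $L_i:A_i\to M$ with pairwise disjoint images. A link homotopy is a path of link maps, so that a component may cross itself but not the other components. We write $LM(M)$ for the set of link homotopy classes. When the $A_i$ are circles this relation is due to Milnor \cite{Mi}, who defined it from the start in a general 3-manifold. For graphs it is called component homotopy \cite{Fl}.

Links of circles in $\R^3$ were classified by Milnor for at most three components, by Levine \cite{Le} for four, and by Habegger and Lin \cite{HL} for any number. The last classification rests on the nilpotent group of string links in a ball. Much less is known in other 3-manifolds. There are linking invariants for two components, due to Schneiderman \cite{Sc} and to Chernov and Rudyak \cite{CR}, and Koschorke \cite{K2} extended Milnor's invariants to certain Brunnian link maps. For graphs in $\R^3$, Fleming \cite{Fl} decided when a link map splits, and Kotorii and Mizusawa \cite{KM} treated the almost trivial case of the related problem for handlebodies. We know of no earlier classification for general $M$, nor for general graphs.

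Let $\Conf_n(M)$ be the space of ordered configurations of $n$ points in $M$. Koschorke \cite{K1,K2} associates to a link map the homotopy class of $L_1\times\dots\times L_n$. This defines
$$\kappa:LM(M)\to[A_1\times\dots\times A_n,\Conf_n(M)].$$
He asked whether $\kappa$ is injective for circles in $\R^3$, and proved that it is injective on homotopy Brunnian links \cite{K1}, see also \cite{CKS}. DeTurck, Gluck, Komendarczyk, Melvin, Shonkwiler and Vela-Vick \cite{DG} treated three circles in $\R^3$. Cohen, Komendarczyk, Koytcheff and Shonkwiler \cite{CKKS} proved the analogous statement for string links in a ball. Our subject is the general problem, with no hypothesis on the homotopy groups or the orientability of $M$.

\begin{thm}\label{main}
Let $M$ be any connected non-compact 3-manifold. Two link maps of finite connected graphs in $M$ are link homotopic if and only if they have the same invariant $\kappa$.
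\end{thm}

Let $\delta_k:\Conf_n(M)\to\Conf_{n-1}(M)$ delete the $k$-th point. We call a map $f:A_1\times\dots\times A_n\to\Conf_n(M)$ \emph{admissible} if, for every $k$, the composite $\delta_kf$ is homotopic to a map that does not depend on the $k$-th variable. Maps coming from links are clearly admissible. There is no further restriction.

\begin{thm}\label{image}
If $M$ is connected and non-compact, then $\kappa$ is a bijection from $LM(M)$ to the set of homotopy classes of admissible maps.
\end{thm}

Non-compactness cannot be dropped. Indeed $\Conf_2(S^3)\simeq S^3$, so $\kappa$ does not distinguish the Hopf link in $S^3$ from the unlink. However a link homotopy can be moved off any given point $x$, so that $LM(M\sm x)\cong LM(M)$. Thus theorem \ref{image}, applied to $M\sm x$, classifies link maps in closed manifolds as well.

The strategy has a parallel in Salvatore's work on long knots \cite{Sa}. By a chase in a diagram of fibrations, he identifies the knot space with the homotopy fiber of a map between two larger spaces, built from configurations and from their pairwise directions. A section of this map splits off an excess factor that has nothing to do with knotting. We remove an excess from the space of maps $A_1\times\dots\times A_n\to\Conf_n(M)$, one component at a time, by passing to the fibers of forgetful maps. The sections place a point far away, which is why $M$ must be non-compact. What remains is a space $\F(M)$ of \emph{formal links}, defined in section \ref{two}. It is a concrete form of the multilinear approximation of Munson and Voli\'c \cite{MV}, although we do not need this interpretation.

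\begin{thm}\label{formal}
For every connected 3-manifold $M$, closed or not, the natural map $LM(M)\to\pi_0\F(M)$ is a bijection.
\end{thm}

The proof compares two rows of fibrations and does not use string links or Milnor's numerical invariants. The idea of puncturing the source and estimating the connectivity of the resulting cubes is taken from Goodwillie and Weiss \cite{GW}. The surjectivity in theorem \ref{formal} is analogous to a theorem of Kosanovi\'c on knots in 3-manifolds \cite{Kos}. The main point is injectivity.

\medskip

The paper is arranged as follows. In section \ref{two} we define formal links and their forgetful fibrations. In section \ref{three} we compare the fibers with actual link complements. In section \ref{four} we turn formal homotopies into link homotopies and prove theorem \ref{formal}. In section \ref{five} we use sections to prove theorems \ref{main} and \ref{image}.

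\section{Formal links and forgetful fibrations}\label{two}

We fix a PL structure on $M$. A \emph{link} is a link map that is a PL embedding, and we often identify it with its image. By general position every link map is link homotopic to a link, and the complement of a link is connected. Each graph $A_i$ is given a base vertex $*$, and is regarded as the base of its cone $cA_i$.

We recall that a map is $c$-connected if all its homotopy fibers are $(c-1)$-connected. For $c=0$ this means that they are non-empty. A commutative square is $c$-cartesian if the map from its initial vertex to the homotopy pullback is $c$-connected. Equivalently, the induced maps between the homotopy fibers of two parallel arrows are $c$-connected, for all base points. If $A$ is a graph, then $\Map(A,-)$ preserves homotopy pullbacks and takes $c$-connected maps to $(c-1)$-connected maps.

Let $N$ be a set of indices of components. For $k\notin N$ we write $N+k$ for $N\cup\{k\}$. For $V\subset N$ put
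$$Q^V_N=\prod_{i\in V}cA_i\times\prod_{i\in N\sm V}A_i .$$

\begin{defi}
The space $\F^V_N(M)$ consists of the families $(f_i)_{i\in N}$ of maps
$$f_i:\{z\in Q^V_N : z_i\in A_i\}\to M$$
such that, for $i\neq j$, we have $f_i(z)\neq f_j(z)$ whenever both are defined. We write $Q_N=Q_N^N$ and $\F_N=\F^N_N$. The space of formal links is $\F(M)=\F_{\{1,\dots,n\}}(M)$.
\end{defi}

A link map $L$ gives a point in each of these spaces, by $f_i(z)=L_i(z_i)$. We have
$$\F^\emptyset_N(M)=\Map\Big(\prod_{i\in N}A_i,\Conf_N(M)\Big),$$
and for $V'\subset V$ there are restriction maps $\F^V_N\to\F^{V'}_N$. The invariant $\kappa$ is the composite $LM(M)\to\pi_0\F_N(M)\to\pi_0\F_N^\emptyset(M)$.

\begin{lem}\label{fib}
Let $N'\subset N$. The map $(f_i)_{i\in N}\mapsto(f_i)_{i\in N'}$ is a Serre fibration from $\F^V_N(M)$ to the space of families indexed by $N'$, with unchanged domains and the same disjointness condition.
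\end{lem}

\begin{proof}
For $U\subset V$ let $Q(U)\subset Q^V_N$ be the subcomplex where $z_i\in A_i$ for all $i\in U$, and put $\bar U=U\cup(N\sm V)$. A point of $\F^V_N(M)$ is a family of maps $Q(U)\to\Conf_{\bar U}(M)$, compatible with restriction and with deleting points. We lift a homotopy over the $Q(U)$ by descending induction on $U$. At each step we must lift along $\Conf_{\bar U}(M)\to\Conf_{\bar U\cap N'}(M)$, relative to the union of the $Q(U')$ with $U'\supsetneq U$. This is possible because that map is a fiber bundle \cite{FN}.
\end{proof}

Let $E^V_N$ be the space of pairs $(f,g)$, with $f\in\F^V_N(M)$ and $g:Q^V_N\to M$, such that $g(z)\neq f_i(z)$ whenever $f_i(z)$ is defined. Lemma \ref{fib}, applied with one additional component that is a point, shows that the projection
$$p:E^V_N\to\F^V_N(M)$$
is a Serre fibration. For any map $p:E\to B$ and any graph $A$ we put
$$\Lambda_A(p)=\{(\gamma:A\to E,\ \beta:cA\to B) : p\gamma=\beta|_A\}.$$
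The exponential law gives, for $k\notin N$,
\begin{equation}\label{exp}
\F^V_{N+k}(M)=\Map(A_k,E^V_N),\qquad \F^{V+k}_{N+k}(M)=\Lambda_{A_k}(p).
\end{equation}

We shall use two ways of fibering $\F_{N+k}(M)$. The first forgets the $k$-th component. If $K$ is a link indexed by $N$, the fiber of $p:E_N^N\to\F_N(M)$ over $K$ is
$$F_K(M)=\{g:Q_N\to M : g(z)\neq K_i(z_i)\text{ whenever }z_i\in A_i\}.$$
We call it the \emph{formal complement} of $K$. It contains $M\sm K$ as the subspace of constant maps. The map $(\gamma,\beta)\mapsto\beta(*)$ is a Serre fibration $\F_{N+k}(M)\to\F_N(M)$. Its fiber over $K$ fibers in turn over the contractible space of those $\beta$ with $\beta(*)=K$, and so is weakly equivalent to the subspace where $\beta$ is constant. This gives a homotopy fiber sequence
\begin{equation}\label{first}
\Map(A_k,F_K(M))\to\F_{N+k}(M)\to\F_N(M),
\end{equation}
natural for inclusions of open sets containing $K$.

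The second forgets all the other components. By lemma \ref{fib} the map $f\mapsto f_k$ is a Serre fibration to $\Map(Q_N\times A_k,M)$, and $Q_N$ is contractible. So for $\ell:A_k\to M$ we have a homotopy fiber sequence
\begin{equation}\label{second}
T_\ell\to\F_{N+k}(M)\to\Map(A_k,M),
\end{equation}
where $T_\ell$ is the space of maps $\beta:cA_k\to\F_N(M)$ such that $\beta(t)\in\F_N(M\sm\ell(t))$ for all $t\in A_k$.

\section{Formal complements and actual complements}\label{three}

We recall the higher Blakers--Massey theorem in the form that we need.

\begin{thm}[Goodwillie {\cite[Theorem 2.3]{G}}]\label{BM}
Let $X_1,\dots,X_r$, with $r\geq1$, be open subsets of a space, all containing the open set $X_0$, with $X_s\cap X_{s'}=X_0$ for $s\neq s'$. Suppose that $X_0\to X_s$ is $k_s$-connected, with $k_s\geq 1$. Then the total homotopy fiber of the cube $U\mapsto X_0\cup\bigcup_{s\in U}X_s$ is $\sum_s(k_s-1)$-connected.
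\end{thm}

Let $W$ be a connected 3-manifold without boundary, and $K$ a link in $W$ indexed by $N$. A \emph{system of obstacles} $Z=(Z_1,\dots,Z_r)$, with $r\geq0$, consists of closed subpolyhedra of $W$ of dimension at most one, disjoint from each other and from $K$. They need not be compact or connected. Choose a base point $y$ outside $K$ and the obstacles. Let $\Phi_K(W;Z)$ be the space of maps $g:[0,1]^r\times Q_N\to W$ such that
$$\begin{cases}
g(u,z)\neq K_i(z_i)&\text{if } z_i\in A_i,\\
g(u,z)\notin Z_s&\text{if } u_s=0,\\
g(u,z)=y&\text{if } u_s=1\text{ for some }s.
\end{cases}$$
This is the total homotopy fiber of the cube $U\mapsto F_K(W\sm\bigcup_{s\notin U}Z_s)$. For $r=0$ it is $F_K(W)$. For one more obstacle $Z'$ there is a homotopy fiber sequence
\begin{equation}\label{obst}
\Phi_K(W;Z,Z')\to\Phi_K(W\sm Z';Z)\to\Phi_K(W;Z).
\end{equation}

Now let $A\subset W$ be an embedded finite connected graph. Choose a maximal tree, and cut each remaining edge at its midpoint into two open arcs. Let $a$ be the union of the first halves, $b$ the union of the second halves, and $A^0=A\sm(a\cup b)$. Thus $A^0$ is the maximal tree together with the midpoints. Both $A^0\cup a$ and $A^0\cup b$ are trees, and $a,b$ are disjoint closed subpolyhedra of $W\sm A^0$. For a functor $G$ of open subsets of $W$ we define the homotopy pullback
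$$\widehat G=G\big(W\sm(A^0\cup a)\big)\times^h_{G(W\sm A^0)}G\big(W\sm(A^0\cup b)\big).$$
It receives a canonical map from $G(W\sm A)$.

In the next lemma $G$ is either $\F_N(-)$, or $\Phi_K(-;Z)$ with $K$, $Z$ and $y$ disjoint from $A$. In both cases $A$ has a compact neighborhood $R$ with the following property: $G$ is defined on the open sets containing $W\sm R$, and embeddings between them that are the identity outside $R$ act continuously by composition. For a compact subpolyhedron $S\subset A$ we put $Y(S)=G(W\sm S)$, and $Y=G(W)$. We also put
$$T(S)=\{\beta:cA\to Y : \beta(t)\in Y(t)\text{ for all }t\in S\}.$$
The constant maps give an inclusion $Y(S)\to T(S)$.

\begin{lem}\label{compare}
Let $c\geq1$. Suppose that $Y(S\cup t)\to Y(S)\times^h_YY(t)$ is $c$-connected for every finite set $S\subset A$ and every point $t\in A\sm S$. Then, up to weak equivalence, $Y(A)\to T(A)$ is the composite of the canonical map $Y(A)\to\widehat G$ and a $(c-1)$-connected map $\widehat G\to T(A)$.
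\end{lem}

\begin{proof}
The spaces $Y(t)$ form a fiber bundle over $A$. Indeed a point of $A$ can be carried to the nearby ones by a continuous family of homeomorphisms supported in $R$. Let $\Gamma(S)$ be the space of sections over $S$. Then $T(S)$ is the pullback of
$$\Gamma(S)\to\Map(S,Y)\leftarrow\Map(cA,Y),$$
and also the homotopy pullback, since the right arrow is a fibration. Each of the three terms takes unions to homotopy pullbacks. Hence
\begin{equation}\label{sheaf}
T(S\cup S')\simeq T(S)\times^h_{T(S\cap S')}T(S').
\end{equation}

Suppose that $S'$ is obtained from $S$ by replacing a component that is a tree by one of its points. Then $T(S)\to T(S')$ is a weak equivalence, by the description just given. So is $Y(S)\to Y(S')$. Namely a small regular neighborhood $D$ of the tree is a ball, and both $W\sm S$ and $W\sm S'$ are obtained from $W\sm(S\cup\operatorname{int}D)$ by attaching an open collar to $\partial D$. Both can therefore be pushed into $W\sm(S\cup D)$ by isotopies of embeddings supported in $R$.

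The map $Y(S)\to T(S)$ is a weak equivalence if $S$ is empty or a point, and hence also if $S$ is a tree. For finite $S$ it is $c$-connected, by induction on the number of points. In fact in
$$Y(S\cup t)\to Y(S)\times^h_YY(t)\to T(S)\times^h_{T(\emptyset)}T(t)\simeq T(S\cup t)$$
the first map is $c$-connected by hypothesis, and the second is a base change of $Y(S)\to T(S)$. It follows that $Y(A^0)\to T(A^0)$ is $c$-connected.

Finally consider
$$\widehat G=Y(A^0\cup a)\times^h_{Y(A^0)}Y(A^0\cup b)\longrightarrow T(A^0\cup a)\times^h_{T(A^0)}T(A^0\cup b).$$
The target is weakly equivalent to $T(A)$ by (\ref{sheaf}). The maps on the outer terms are weak equivalences and the map on the middle term is $c$-connected. So the map of homotopy pullbacks is $(c-1)$-connected.
\end{proof}

\begin{prop}\label{conn}
Let $q$ be the number of the obstacles $Z_1,\dots,Z_r$ that are finite sets.
\begin{enumerate}
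\item[(a)] The space $\Phi_K(W;Z)$ is $q$-connected.
\item[(b)] Let $r\geq2$. The square formed by the spaces $\Phi_K(W\sm Z';Z_1,\dots,Z_{r-2})$, for $Z'=Z_{r-1}\cup Z_r,\ Z_{r-1},\ Z_r,\ \emptyset$, has connected homotopy pullback and is $(q+1)$-cartesian.
\item[(c)] If $K$ is the union of a link $K'$ and one more component $A$, then the inclusion $\Phi_{K'}(W\sm A;Z)\to\Phi_K(W;Z)$ is $(q+1)$-connected.
\end{enumerate}
\end{prop}

\begin{proof}
For a given $K$, statement (a) for all $W$ and $Z$ implies (b). Indeed the vertices of the square are connected, and by (\ref{obst}) so are the homotopy fibers of its edges. So the homotopy pullback is connected. The homotopy fiber of the map to it from the initial vertex is $\Phi_K(W;Z)$, which is $q$-connected.

We prove (a) and (c) by induction on the number of components of $K$. Let $K$ be empty. If $r=0$, then (a) says that $W$ is connected. If $r\geq1$, we apply theorem \ref{BM} to $X_0=W\sm\bigcup_sZ_s$ and $X_s=X_0\cup Z_s$. By general position $X_0\to X_s$ is 1-connected, and it is 2-connected if $Z_s$ is finite. This gives (a).

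Now let $K=K'\cup A$ and $G=\Phi_{K'}(-;Z)$. By the exponential law the map in (c) is $Y(A)\to T(A)$. Statement (b) for $K'$, with the two additional finite obstacles $S$ and $t$, gives the hypothesis of lemma \ref{compare} with $c=q+3$. So $\widehat G\to T(A)$ is $(q+2)$-connected. Statement (b) for $K'$ in $W\sm A^0$, with the additional obstacles $a$ and $b$, shows that $Y(A)\to\widehat G$ is $(q+1)$-connected. This proves (c). Since $Y(A)$ is $q$-connected by induction, (a) follows.
\end{proof}

Applying (c) once for each component we obtain the following.

\begin{cor}\label{one}
The inclusion $\Phi_\emptyset(W\sm K;Z)\to\Phi_K(W;Z)$ is 1-connected. In particular $W\sm K\to F_K(W)$ is 1-connected.
\end{cor}

\begin{cor}\label{onto}
Every path component of $\F_N(M)$ contains a link.
\end{cor}

\begin{proof}
We use induction on $N$. By (\ref{first}) a point of $\F_{N+k}(M)$ can be joined to a point of $\Map(A_k,F_K(M))$, for some link $K$. By corollary \ref{one} a map from a graph to $F_K(M)$ can be deformed into $M\sm K$, and then to an embedding.
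\end{proof}

\begin{cor}\label{points}
If $S$ and $S'$ are disjoint finite subsets of $M$, then the map
$$\F_N(M\sm(S\cup S'))\to\F_N(M\sm S)\times^h_{\F_N(M)}\F_N(M\sm S')$$
is 2-connected.
\end{cor}

\begin{proof}
Write this map as $X_N\to P_N$. For empty $N$ both spaces are points. The map for $N+k$ factors as
$$X_{N+k}\to X_N\times^h_{P_N}P_{N+k}\to P_{N+k},$$
and the second arrow is 2-connected by induction. We examine the first arrow on homotopy fibers over $X_N$. By corollary \ref{onto} it is enough to do this over a link $K$ in $M\sm(S\cup S')$. By (\ref{first}) the map of fibers is obtained by applying $\Map(A_k,-)$ to
$$F_K(M\sm(S\cup S'))\to F_K(M\sm S)\times^h_{F_K(M)}F_K(M\sm S').$$
This last map is 3-connected by proposition \ref{conn}(b). So the first arrow is 2-connected too.
\end{proof}

\section{From formal homotopies to link homotopies}\label{four}

In this section we prove theorem \ref{formal}. We need two geometric facts. The first is standard.

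\begin{lem}\label{drag}
Let $K\cup\ell$ be a link, with $\ell$ one of its components, and let $\ell_s$ be a homotopy in $M$ from $\ell$ to a PL embedding $\ell'$. There is a link homotopy from $K\cup\ell$ to a link $K'\cup\ell'$ whose last component is homotopic to $\ell_s$ relative to the ends.
\end{lem}

\begin{proof}
By general position we may replace $\ell_s$ by a finite sequence of ambient isotopies and crossing changes. An ambient isotopy carries $K$ along. A crossing change takes place in a neighborhood of an arc with its ends on the graph, and this neighborhood can be made as thin as we like at the cost of an isotopy. Before performing it we move $K$ slightly off the arc.
\end{proof}

The second is due to Milnor for circles \cite{Mi}. The argument is local, and we recall it.

\begin{lem}\label{milnor}
Let $L$ be a link, let $j\neq k$, and put $X=M\sm\bigcup_{i\neq j}L_i$. Let $H\subset\pi_1X$ be the subgroup generated by all meridians of the edges of $L_k$. Suppose that $L_j$ and $L_j':A_j\to X$ induce conjugate homomorphisms $\pi_1A_j\to\pi_1X/[H,H]$. Then replacing $L_j$ by $L_j'$ does not change the link homotopy class of $L$.
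\end{lem}

\begin{proof}
After a homotopy in $X$, the two maps agree on a maximal tree and differ on each other edge by an element of $[H,H]$. The set of meridians, with arbitrary tails, is closed under conjugation and inversion. So $[H,H]$ is generated by commutators of two meridians, and it is enough to insert one such commutator in an edge of $L_j$.

By general position the two meridian discs and their tails have a neighborhood that is a ball, meeting the link in a trivial tangle of three strands. Two strands belong to $L_k$ and the third to $L_j$. The insertion replaces this tangle by the Borromean one. Up to link homotopy in the ball, the Borromean tangle is also obtained by inserting in the first strand a commutator of meridians of the second and the third. That commutator is null-homotopic once the first strand may cross the second, which is allowed here.
\end{proof}

Such commutators appear in the critical case of theorem \ref{BM}.

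\begin{thm}[Brown--Loday {\cite[Section 3]{BL}}]\label{BLthm}
In theorem \ref{BM} let $r=2$ and $k_1=k_2=1$, and let $X_0$ be connected. The fundamental group of the total homotopy fiber is the non-abelian tensor product $\pi_2(X_1,X_0)\otimes\pi_2(X_2,X_0)$, and it maps to $\pi_1X_0$ by $u\otimes v\mapsto[\partial u,\partial v]$. Consequently the kernel of the surjection
$$\pi_1X_0\to\pi_1\big(X_1\times^h_{X_1\cup X_2}X_2\big)$$
is $[H_1,H_2]$, where $H_s$ is the kernel of $\pi_1X_0\to\pi_1X_s$.
\end{thm}

Let $A\subset M$ be an embedded finite connected graph and put $X=M\sm A$. We use the notation $A^0$, $a$, $b$ and $\widehat G$ of section \ref{three}, with $W=M$. The following is the main step.

\begin{prop}\label{key}
Let $K$ and $K'$ be links in $X$ that lie in the same path component of $\widehat\F_N$. There is a link $K''$ in $X$ such that $K''\cup A$ is link homotopic to $K\cup A$ in $M$, and $K''$ lies in the same path component of $\F_N(X)$ as $K'$.
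\end{prop}

\begin{proof}
Let $N=\{1,\dots,m\}$ and write $[j]=\{1,\dots,j\}$. Call a path $\omega$ in $\widehat\F_N$ from $K$ to $K'$ \emph{$j$-reduced} if its image in $\widehat\F_{[j]}$ is homotopic, relative to the ends, to a path coming from $\F_{[j]}(X)$. Every path is 0-reduced. Suppose that $\omega$ is $(j-1)$-reduced. We will change the component $K_j$, without changing the link homotopy class of $K\cup A$, so that the new link is joined to $K'$ by a $j$-reduced path. After $m$ steps this proves the proposition.

Let $J$ be the sublink of $K$ indexed by $[j-1]$. Let $J^+$ consist of all components of $K$ except $K_j$, and put $G(U)=U\sm J^+$. There is a commutative diagram
$$\begin{CD}
\Map(A_j,G(X)) @>>> \Map(A_j,F_J(X)) @>>> \F_{[j]}(X) @>>> \F_{[j-1]}(X)\\
@VVV @VVV @VVV @VVV\\
\Map(A_j,\widehat G) @>>> \Map(A_j,\widehat F_J) @>>> \widehat\F_{[j]} @>>> \widehat\F_{[j-1]}.
\end{CD}$$
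By (\ref{first}) the last three terms of each row form a homotopy fiber sequence over $J$.

We claim that the left square is 0-cartesian. Put $M^0=M\sm A^0$. The space $\widehat G$ is connected by proposition \ref{conn}(b). The map from the homotopy fiber of $G(X)\to\widehat G$ to that of $F_J(X)\to\widehat F_J$ is the composite
$$\Phi_\emptyset(M^0\sm J^+;a,b)\to\Phi_\emptyset(M^0\sm J;a,b)\to\Phi_J(M^0;a,b).$$
The first arrow has connected target and has homotopy fiber $\Phi_\emptyset(M^0\sm J;a,b,J^+\sm J)$, which is connected. So it is 1-connected. The second arrow is 1-connected by corollary \ref{one}. Hence the square formed by $G(X)$, $F_J(X)$, $\widehat G$ and $\widehat F_J$ is 1-cartesian. Applying $\Map(A_j,-)$ proves the claim.

Now we chase the diagram. Let $\omega_j$ be the image of $\omega$ in $\widehat\F_{[j]}$. Its projection to $\widehat\F_{[j-1]}$ is homotopic to a path in $\F_{[j-1]}(X)$. Up to homotopy, this path lifts to a path $\sigma$ in $\F_{[j]}(X)$ that ends at the sublink of $K'$ indexed by $[j]$ and starts at a point $x\in\Map(A_j,F_J(X))$. The path $\omega_j\sigma^{-1}$ has null-homotopic projection. It is therefore homotopic, relative to the ends, to a path $\eta$ in $\Map(A_j,\widehat F_J)$ from $K_j$ to $x$.

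The pair $(\eta,x)$ is a point in the homotopy fiber over $K_j$ of the second vertical arrow. By the claim, it can be joined to a point coming from the homotopy fiber of the first vertical arrow. This means that $\eta\simeq\epsilon\sigma'$, where $\epsilon$ is a path in $\Map(A_j,\widehat G)$ from $K_j$ to a map $K_j^1:A_j\to G(X)$, and $\sigma'$ is a path in $\Map(A_j,F_J(X))$ from $K_j^1$ to $x$. We may assume that $K_j^1$ is a PL embedding. Let $K^1=J^+\cup K_j^1$.

Adding the fixed components $J^+$ defines a map $\Map(A_j,\widehat G)\to\widehat\F_N$, which lifts the map to $\widehat\F_{[j]}$ in the diagram. So $\epsilon$ can be regarded as a path in $\widehat\F_N$ from $K$ to $K^1$. The path $\epsilon^{-1}\omega$ joins $K^1$ to $K'$, and its image in $\widehat\F_{[j]}$ is homotopic to $\sigma'\sigma$. Thus it is $j$-reduced.

It remains to compare $K\cup A$ with $K^1\cup A$. The maps $K_j$ and $K_j^1$ to $G(X)=M\sm(A\cup J^+)$ become homotopic in $\widehat G$. Apply theorem \ref{BLthm} to $X_0=G(X)$, $X_1=X_0\cup a$ and $X_2=X_0\cup b$. The groups $H_1$ and $H_2$ are generated by meridians of $a$ and of $b$. So the kernel of the surjection $\pi_1G(X)\to\pi_1\widehat G$ lies in $[H,H]$, where $H$ is generated by the meridians of $A$. By lemma \ref{milnor} the two links are link homotopic.
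\end{proof}

\medskip

\noindent{\em Proof of theorem \ref{formal}.}
Surjectivity is corollary \ref{onto}. We prove injectivity by induction on $n$, for all $M$ at once. There is nothing to prove for $n=0$. Let $N=\{1,\dots,n-1\}$, and let $K\cup\ell$ and $K'\cup\ell'$ be links joined by a path in $\F_{N+n}(M)$.

This path projects to a homotopy from $\ell$ to $\ell'$. After changing the first link by the link homotopy of lemma \ref{drag}, we may assume that $\ell=\ell'$ and that the projection is a null-homotopic loop. By (\ref{second}) the links $K$ and $K'$ then lie in the same path component of $T_\ell$.

Let $A$ be the image of $\ell$. Then $T_\ell$ is the space $T(A)$ for the functor $G=\F_N$. By corollary \ref{points}, lemma \ref{compare} applies with $c=2$. So $\widehat\F_N\to T(A)$ is 1-connected, and $K$ and $K'$ lie in the same path component of $\widehat\F_N$.

Let $K''$ be given by proposition \ref{key}. By the inductive hypothesis for the connected 3-manifold $M\sm A$, the links $K''$ and $K'$ are link homotopic in $M\sm A$. Hence $K\cup\ell$, $K''\cup\ell$ and $K'\cup\ell$ are all link homotopic in $M$. \hfill$\Box$

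\section{Sections and Koschorke's invariant}\label{five}

From now on $M$ is not compact. By (\ref{exp}) we pass from Koschorke's mapping space to the space of formal links in $n$ steps, each of which replaces $\Map(A,E)$ by $\Lambda_A(p)$. We show that no path components are identified in these steps, because the fibrations have sections over compact sets.

\begin{lem}\label{section}
Let $K$ be a link indexed by $N$, let $y\in M\sm K$, and let $e=(K,y)\in E^V_N$. If $F$ is the fiber of $p:E^V_N\to\F^V_N(M)$ through $e$, then $\pi_j(F,e)\to\pi_j(E^V_N,e)$ is injective for all $j\geq1$.
\end{lem}

\begin{proof}
It is enough to show that $p$ is surjective on $\pi_{j+1}$. Let $u:S^{j+1}\to\F^V_N(M)$ be based at $K$. The images of all the maps in this family lie in a compact set, and so they miss some point $y'\in M$. Adding the constant map $y'$ gives a lift of $u$ based at $(K,y')$. A path from $y'$ to $y$ in $M\sm K$ gives a path in $F$. Moving the base point along it does not change the projected class.
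\end{proof}

\begin{lem}\label{split}
Let $p:E\to B$ be a Serre fibration, $A$ a finite connected graph, and $\rho:\Lambda_A(p)\to\Map(A,E)$ the projection. Let $x=(\gamma,\beta)\in\Lambda_A(p)$, and let $F$ be the fiber of $p$ through $e=\gamma(*)$. Suppose that $\pi_j(F,e)\to\pi_j(E,e)$ is injective for $j=1,2$. Then the preimage under $\rho$ of the path component of $\rho(x)$ is the path component of $x$, and $\rho$ is injective on $\pi_1(\Lambda_A(p),x)$.
\end{lem}

\begin{proof}
By the homotopy extension property, evaluation at $*$ makes both $\Lambda_A(p)$ and $\Map(A,E)$ fibrations over $E$, and $\rho$ is a map over $E$. Let $\Lambda_e$ be the fiber of the first over $e$. It fibers over the contractible space of based maps $cA\to B$, and so is weakly equivalent to the based mapping space $\Map_*(A,F)$. Thus on the fibers over $e$ the map $\rho$ is equivalent to $(\Omega F)^g\to(\Omega E)^g$, where $g$ is the first Betti number of $A$. This map is injective on $\pi_0$, and on $\pi_1$ at every base point.

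Suppose that there is a path from $\rho(x')$ to $\rho(x)$. Project it to $E$ and lift the result to a path in $\Lambda_A(p)$ from $x'$ to a point $x''\in\Lambda_e$. Then $\rho(x'')$ and $\rho(x)$ are the ends of two lifts with the same origin, so they lie in the same path component of the fiber. Hence so do $x''$ and $x$. This proves the first statement.

A class in the kernel of $\rho$ on $\pi_1$ maps trivially to $\pi_1E$, and so comes from some $\xi\in\pi_1(\Lambda_e,x)$. Then $\rho(\xi)$ is the boundary of some $\zeta\in\pi_2(E,e)$. By naturality and injectivity on the fibers, $\xi$ is the boundary of $\zeta$ in the first fibration. So the given class is trivial.
\end{proof}

Applying the two lemmas once for each element of $V$ gives the following.

\begin{prop}\label{restrict}
Let $L$ be a link indexed by $N$, and let $\rho:\F^V_N(M)\to\F^\emptyset_N(M)$ be the restriction. The preimage of the path component of $\rho(L)$ is the path component of $L$, and on this component $\rho$ is injective on fundamental groups.
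\end{prop}

\medskip

\noindent{\em Proof of theorem \ref{main}.}
If two links have the same invariant $\kappa$, then they lie in the same path component of $\F(M)$, by proposition \ref{restrict} with $V=N$. By theorem \ref{formal} they are link homotopic. The converse is clear. \hfill$\Box$

\medskip

\noindent{\em Proof of theorem \ref{image}.}
We must show that an admissible map $f\in\F_N^\emptyset(M)$ is homotopic to the map of a link. We use induction on $n$, the case $n=0$ being trivial. By corollary \ref{onto} it is enough to extend $f$ to a point of $\F_N(M)$.

Suppose that $f$ has been extended to $x\in\F^V_N(M)$, and let $k\in N\sm V$ and $N'=N\sm\{k\}$. By (\ref{exp}) we can regard $x$ as a map $A_k\to E^V_{N'}$. It extends to a point of $\F^{V+k}_N(M)$ exactly when $px:A_k\to\F^V_{N'}(M)$ is null-homotopic.

The composite $\rho px:A_k\to\F^\emptyset_{N'}(M)$ is adjoint to $\delta_kf$, and so is null-homotopic. Its value at $*$ is the restriction of $\delta_kf$ to $z_k=*$. This restriction is again admissible, because the deleting maps commute. By induction it is homotopic to the map of a link $K$. By proposition \ref{restrict} the map $px$ lands in the path component of $K$, where $\rho$ is injective on fundamental groups. Hence $px$ is trivial on $\pi_1A_k$. Since $A_k$ is a connected graph, $px$ is null-homotopic. After $n$ such steps we reach $V=N$. \hfill$\Box$

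\medskip

As an application, link homotopy does not detect the wildness of the ends of a 3-manifold.

\begin{cor}
Let $M\subset M'$ be an open embedding of connected non-compact 3-manifolds that is a homotopy equivalence. Then $LM(M)\to LM(M')$ is a bijection.
\end{cor}

\begin{proof}
For a finite set $S\subset M$, the inclusion $M\sm S\to M'\sm S$ is an isomorphism on $\pi_1$. By excision and the five lemma it is also an isomorphism on the homology of universal covers. So it is a homotopy equivalence. By the fibrations of \cite{FN}, so are all the maps $\Conf_k(M)\to\Conf_k(M')$. They commute with deleting points, and therefore identify the admissible classes for $M$ and $M'$. We conclude by theorem \ref{image}.
\end{proof}

\end{document}
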